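# Equidistribution of Roots of Cubic Congruences to Prime Moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that if $f$ is an irreducible cubic polynomial with integer coefficients, then the fractions $r/p$, with $p$ prime and $f(r)\equiv0\pmod p$, are equidistributed modulo one. This was previously known only in degree two. The sieve reduces the problem to sums over a three-dimensional lattice. A Bessel inequality, modelled on the one arising from the concatenation theorems of Tao and Ziegler, lets us deduce cancellation over the whole lattice from cancellation along a convenient family of short lines.

## 1. Introduction

### 1.1. Roots to prime moduli

Let $p=a^2+b^2$ be a prime. Then $r\equiv a\bar b\pmod p$ is a root of $r^2+1\equiv0\pmod p$, and reciprocity gives
$$\frac rp\equiv-\frac{\bar a}{b}+\frac{a}{bp}\pmod 1,$$
where in a fraction the bar denotes inversion modulo the denominator. The distribution of $r/p$ is thus governed by Kloosterman sums. Duke, Friedlander and Iwaniec [1] used this link to prove that the roots of an irreducible quadratic of negative discriminant are equidistributed to prime moduli. Tóth [16] treated positive discriminants.

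The same is conjectured in every higher degree; see [11, Appendix A]. We settle the cubic case.

**Theorem 1.1 (Equidistribution of cubic roots).** *Let $f$ be a cubic polynomial with integer coefficients that is irreducible over $\mathbb Q$, and let $I,I'\subset\mathbb R/\mathbb Z$ be intervals. Then the number of pairs $(p,r)$ with $p\le x$ prime, $r\in\mathbb Z/p\mathbb Z$, and*
$$f(r)\equiv0\pmod p,\qquad r/p\in I,\qquad r^2/p\in I'$$
*is $(|I||I'|+o(1))\,x/\log x$ as $x\to\infty$.*

When the modulus runs over all integers, equidistribution in any degree is due to Hooley [8], and Kowalski and Soundararajan [11] obtained a version for several powers of $r$. Those arguments rest on the Chinese remainder theorem and need moduli with many prime factors. For prime moduli and degree at least three, even the density of the fractions $r/p$ appears to have been known only under Bouniakowsky's conjecture [4]. Cubic roots were parametrised in [9], [17], and short sums over them were estimated by Heath-Brown [6] and Ermoshin [3] in work on the largest prime factor of $f(n)$.

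We pass to the language of ideals. Fix a cubic field $K$, with ring of integers $\mathcal O$, discriminant $D$ and different $\mathfrak D$. Write $e(x):=e^{2\pi ix}$.

**Definition 1.2 (Root phases).** A non-zero ideal $\mathfrak a\subset\mathcal O$ is *cyclic* if $\mathcal O/\mathfrak a\cong\mathbb Z/N\mathfrak a\,\mathbb Z$. Let $\lambda\in K$, and suppose that $d\lambda\in\mathcal O$ for some positive integer $d$ coprime to $N\mathfrak a$. If $\mathfrak a$ is cyclic, then $\lambda\equiv r\pmod{\mathfrak a}$ for some integer $r$, and we set
$$\psi_\lambda(\mathfrak a):=e(r/N\mathfrak a).$$
If $\mathfrak a$ is not cyclic, we set $\psi_\lambda(\mathfrak a):=0$.

**Theorem 1.3 (Weyl sums over prime ideals).** *For every $\theta\in K\setminus\mathbb Q$ one has*
$$\sum_{N\mathfrak p\le x}\psi_\theta(\mathfrak p)=o(x/\log x),$$
*where the finitely many undefined terms are omitted.*

Let $K=\mathbb Q(\vartheta)$ with $f(\vartheta)=0$. For all large $p$, the roots of $f$ modulo $p$ correspond to the prime ideals of norm $p$. So Theorem 1.1 follows from Theorem 1.3 with $\theta=h_1\vartheta+h_2\vartheta^2$, by Weyl's criterion and the prime ideal theorem.

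### 1.2. Frequencies with large denominator

Theorem 1.3 will follow from an estimate in which the denominator of $\lambda$ is allowed to be very large. Fix an integral ideal $\mathfrak c$ in each ideal class, and let $\Delta$ be the product of $|D|$ and their norms. Let $|\lambda|_\infty$ be the largest modulus of a conjugate of $\lambda$. We consider $\lambda\in K$, an ideal $\mathfrak e\subset\mathcal O$ and a positive integer $d$ with
$$\lambda\notin\mathbb Q,\qquad\lambda\mathfrak e\subset\mathcal O,\qquad d\in\mathfrak e,\qquad\Delta\mid d.\tag{1.1}$$

**Theorem 1.4 (Large denominators).** *For every $0<\varepsilon\le1$ there is $\delta>0$ with the following property. Let $M\ge1$, let $\lambda,\mathfrak e,d$ obey (1.1), and suppose that*

*(i) $N\mathfrak e\le M^{2-\varepsilon}$;*

*(ii) $d\le M^3$ and $|\lambda|_\infty\le M^{1/4}$.*

*Then*
$$\sum_{N\mathfrak a\le M,\ (N\mathfrak a,d)=1}\psi_\lambda(\mathfrak a)\ll_{K,\varepsilon}M^{1-\delta}.$$

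The exponents in (ii) are unimportant. The exponent $2$ in (i) is exactly what the sieve of [1] requires, for both its linear and its bilinear sums. We deduce Theorem 1.3 in Section 2. The proof of Theorem 1.4 is sketched in Section 3 and carried out in Sections 4–7. It has two main ingredients, which we state next.

### 1.3. From local to global cancellation

The concatenation theorems of Tao and Ziegler [15] show that structure along two directions separately forces structure along their sum. One consequence is a Bessel inequality [15, Corollary 1.22, Theorem 1.23]: a function with no global structure can be structured along only a few of the directions in a large family. In particular, the averages of any bounded function along most directions are all determined by a single global object.

We use this principle to choose our directions. Since almost all directions carry the same information, it is enough to prove cancellation along a well distributed subfamily, which we may select for its arithmetic convenience.

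Here is the form that we need. Let $\mathcal S(X)$ be the set of primitive $\xi\in\mathbb Z^3$ with $X/2<|\xi|\le X$, and put $\Lambda_\gamma:=\{\xi\in\mathbb Z^3:\xi\cdot\gamma=0\}$. For finitely supported $u:\mathbb Z^3\to\mathbb C$, define the global norm
$$\|u\|_X:=X^{-3}\sup_{s,b,\Phi}\Big|\sum_{\xi\equiv b\ (s)}u(\xi)\Phi(\xi/X)\Big|.$$
The supremum is over $s\ge1$, $b\in\mathbb Z^3$, and $\Phi:\mathbb R^3\to\mathbb C$ with $\|\Phi\|_{\rm Lip}\le1$, where $\|\Phi\|_{\rm Lip}$ is the sum of $\sup|\Phi|$ and the Lipschitz constant.

**Theorem 1.5 (Bessel inequality for planes).** *There is an absolute constant $c>0$ such that the following holds whenever $1\le L\le X^{1/10}$ and $H=X^2/L$.*

*(i) If $|u|\le1$ and $u$ is supported on $\mathcal S(X)$, then*
$$\frac1{H^3}\sum_{\gamma\in\mathcal S(H)}\Big|\frac1L\sum_{\xi\in\Lambda_\gamma}u(\xi)\Big|^2\ll(\|u\|_X+1/L)^c.$$

*(ii) If $|G|\le1$ and $G$ is supported on $\mathcal S(H)$, then*
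$$\frac1{X^3}\sum_{\xi\in\mathcal S(X)}\Big|\frac X{H^2}\sum_{\gamma\in\Lambda_\xi}G(\gamma)\Big|^2\ll(\|G\|_H+1/L)^c.$$

Our family of planes is not translation invariant, and we need polynomial bounds, so we cannot quote [15]. We give a direct proof in Section 6. Its reduction to the large sieve follows Heath-Brown's treatment of bilinear sums for $x^3+2y^3$ in [7].

### 1.4. Phases with a common source

The second ingredient disposes of an oscillating factor about which nothing is known, provided that many sums involve characters of one and the same sequence. We write $[T]:=\mathbb Z\cap[1,T]$ and use $\mathbb E$ for averages.

**Proposition 1.6 (Common source).** *Let $Z$ be a finite abelian group, let $z:[T]\to Z$ be any map, and let $\chi_1,\dots,\chi_J$ be characters of $Z$. Let $b,\omega_1,\dots,\omega_J:[T]\to\mathbb C$ be bounded by $1$, and put $\omega_S:=\prod_{j\in S}\omega_j$. Let $\ell\ge1$, and suppose that $|\mathbb E_{t\in[T]}\,\omega_S(t)\overline{\omega_{S'}(t)}|\le\eta$ for all distinct $S,S'\subset[J]$ of size $\ell$. Then*
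$$\Big(\mathbb E_{j\in[J]}\big|\mathbb E_{t\in[T]}\,b(t)\chi_j(z(t))\omega_j(t)\big|\Big)^\ell\ll_\ell|Z|^{1/2}J^{-\ell/2}+\eta^{1/2}+J^{-1}.$$

*Proof.* After multiplying each $\omega_j$ by a constant of modulus one, we may drop the inner absolute values. By Hölder's inequality the left side is then at most $\mathbb E_t|\mathbb E_j\chi_j(z(t))\omega_j(t)|^\ell$. Expand the $\ell$-th power. Tuples with a repeated index contribute $O_\ell(1/J)$.

Group the remaining terms by the character $\chi_S:=\prod_{j\in S}\chi_j$, and let $N_\chi$ be the number of sets $S$ of size $\ell$ with $\chi_S=\chi$. By Cauchy–Schwarz, these terms contribute at most
$$\frac{\ell!}{J^\ell}\sum_\chi\mathbb E_t\Big|\sum_{S:\,\chi_S=\chi}\omega_S(t)\Big|\le\frac{\ell!}{J^\ell}\sum_\chi\big(N_\chi+\eta N_\chi^2\big)^{1/2}.$$
Since $\sum_\chi N_\chi\le J^\ell$ and there are $|Z|$ characters, the bound follows. ∎

Taking a high power in order to force collisions is a classical device, familiar from the methods of Vinogradov, Burgess and Karatsuba. Here it allows $J$ to be an arbitrarily small power of $|Z|$.

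### 1.5. Notation

Implied constants may depend on $K$, $\theta$ and $\varepsilon$ unless we say otherwise; in Section 6 they are absolute. The letter $\delta$ denotes a positive quantity depending only on $\varepsilon$, which may change between occurrences. We write $\mu$ for the Möbius function, and $p$ always denotes a prime.

## 2. The sieve argument

In this section we deduce Theorem 1.3 from Theorem 1.4, using a version of the sieve in [1].

Fix a positive multiple $d_0$ of $\Delta$ with $d_0\theta\in\mathcal O$. Put $\rho(n):=\sum_{N\mathfrak a=n}\psi_\theta(\mathfrak a)$ if $(n,d_0)=1$, and $\rho(n):=0$ otherwise. Then $|\rho(n)|\le\tau_3(n)=n^{o(1)}$. Let $\rho^\flat:=\mu^2\rho$. Fix $0<\varepsilon<1/100$ and let $x$ be large. The ideals $\mathfrak a,\mathfrak b,\mathfrak b'$ below have norms coprime to $d_0$.

Let $\mathfrak b$ be cyclic of norm $n$. Write $\theta\equiv r\pmod{\mathfrak b}$ with $0\le r<n$, and set $\theta_{\mathfrak b}:=(\theta-r)/n$. Then $|\theta_{\mathfrak b}|_\infty\ll1$ and
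$$\theta_{\mathfrak b}\cdot d_0n\mathfrak b^{-1}\subset\mathcal O,\qquad N(n\mathfrak b^{-1})=n^2.\tag{2.1}$$
If $\mathfrak a$ has norm $m$ coprime to $n$, then $\mathfrak{ab}$ is cyclic exactly when $\mathfrak a$ is. In that case $\theta_{\mathfrak b}\equiv r'\pmod{\mathfrak a}$ implies $\theta\equiv r+nr'\pmod{\mathfrak{ab}}$. Hence
$$\psi_\theta(\mathfrak{ab})=\psi_{\theta_{\mathfrak b}}(\mathfrak a)+O(1/m).\tag{2.2}$$

**Lemma 2.1 (Linear sums).** *If $n\le x^{1/2-\varepsilon/2}$, then $\sum_{m\le x/n}\rho^\flat(mn)\ll x^{1-\delta}/n$.*

*Proof.* We first show that
$$\sum_{m\le x/n,\ (m,n)=1}\rho(mn)\ll x^{1-\delta}/n\qquad(n\le x^{1/2-\varepsilon/4}).\tag{2.3}$$
For each cyclic $\mathfrak b$ of norm $n$, use (2.2) and apply Theorem 1.4 with
$$M=x/n,\qquad\lambda=\theta_{\mathfrak b},\qquad\mathfrak e=d_0n\mathfrak b^{-1},\qquad d=d_0n.$$
We have $N\mathfrak e\ll n^2\le M^2x^{-\varepsilon}$, so the hypotheses hold with $\varepsilon/2$ in place of $\varepsilon$. This proves (2.3).

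Let $g$ be the multiplicative function with $g(p)=0$ and $g(p^j)=-1$ for $j\ge2$. Then $\mu^2(m)=\sum g(m_1)$, the sum being over factorisations $m=m_1m_2$ with $(m_1,m_2)=1$. In the lemma we may assume that $n$ is squarefree and $(m,n)=1$, and we insert this identity. For $m_1\le x^{\varepsilon/4}$ we use (2.3) with $nm_1$ in place of $n$. Since $g$ is supported on squarefull numbers, the larger $m_1$ contribute at most $x^{1-\varepsilon/8+o(1)}/n$. ∎

**Lemma 2.2 (Bilinear sums).** *If $x^{\varepsilon/2}\le U\le x^{1/3-\varepsilon}$ and $|a_m|,|b_n|\le1$, then*
$$\Sigma:=\sum_{U<n\le2U}\ \sum_{m\le x/n}a_mb_n\rho^\flat(mn)\ll x^{1-\delta}.$$

*Proof.* Only coprime squarefree $m,n$ contribute. Write $\Sigma$ as a sum over ideals $\mathfrak a,\mathfrak b$ of norms $m,n$, and apply Cauchy–Schwarz in $\mathfrak a$. This gives
$$|\Sigma|^2\ll\frac xU\sum_{\mathfrak b,\mathfrak b'}\Big|\sum_{N\mathfrak a\le M,\ (N\mathfrak a,\,d_0nn')=1}\psi_\theta(\mathfrak{ab})\overline{\psi_\theta(\mathfrak{ab}')}\Big|,$$
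where $\mathfrak b,\mathfrak b'$ are cyclic with norms $n,n'\in(U,2U]$, and $M:=x/\max(n,n')$. The terms with $n=n'$ contribute at most $x^{2+o(1)}/U$.

If $n\ne n'$, then $\lambda:=\theta_{\mathfrak b}-\theta_{\mathfrak b'}$ is irrational, and by (2.2) the summand is $\psi_\lambda(\mathfrak a)+O(1/N\mathfrak a)$. By (2.1) we may take $\mathfrak e=d_0nn'(\mathfrak{bb}')^{-1}$ and $d=d_0nn'$. Since $N\mathfrak e\ll U^4\ll M^2x^{-6\varepsilon}$, Theorem 1.4 bounds the inner sum by $O(M^{1-\delta})$. There are $O(U^2)$ pairs $\mathfrak b,\mathfrak b'$, and the lemma follows. ∎

We now prove Theorem 1.3. Put $z:=x^{1/3-\varepsilon}$, $y:=x^{1/2-\varepsilon}$ and $P:=\prod_{p<z}p$. Let $\beta_1:=1$, let $\beta_p:=-1$ for $z\le p\le y$, and let $\beta_j:=0$ for all other $j$. Consider
$$S:=\sum_{n\le x,\ (n,P)=1}\rho^\flat(n)\sum_{j\mid n}\beta_j=\sum_j\beta_j\sum_{l\mid P}\mu(l)\sum_{m\le x/jl}\rho^\flat(jlm).$$
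By Lemma 2.1, the terms with $l\le x^{\varepsilon/2}$ contribute $O(x^{1-\delta})$.

For larger $l$, multiply the prime factors of $l$ in decreasing order until the product $l_1$ first exceeds $x^{\varepsilon/2}$, and write $l=l_1l_2$. Either $l_1$ is prime or $l_1\le x^\varepsilon$, so $x^{\varepsilon/2}<l_1\le z$. Given $l_1$, the number $l_2$ runs over the squarefree integers with $P^+(l_2)<P^-(l_1)$. Here $P^\pm$ denote the largest and smallest prime factors, and $P^+(1):=1$. We separate this condition using
$$1_{a<b}=\int_0^1e((b-a)t)\sum_{h\in[x]}e(-ht)\,dt\qquad(a,b\in[x]),$$
at the cost of a factor $O(\log x)$. Treating $jl_2m$ as one variable, with a divisor-bounded coefficient, we obtain $O(\log x)$ sums of the kind in Lemma 2.2. Hence $S\ll x^{1-\delta}$.

On the other hand, each $n$ counted in $S$ has at most three prime factors, so $|\rho^\flat(n)|\le27$. Its weight is $1-\#\{p\mid n:p\le y\}$. The $n\le y^2$ contribute $O(x^{1-2\varepsilon})$. Among larger $n$, the primes have weight $1$. A product of two primes has weight $0$ unless its smaller factor lies in $(y,x^{1/2}]$. A product of three primes has its two smaller factors in $[z,x^{1/3+\varepsilon}]$. By the estimates of Chebyshev and Mertens, there are at most $C\varepsilon x/\log x$ integers of these last two kinds, with $C$ absolute. Therefore
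$$\limsup_{x\to\infty}\frac{\log x}{x}\Big|\sum_{p\le x}\rho(p)\Big|\le54C\varepsilon.$$
As $\varepsilon$ is arbitrary, Theorem 1.3 follows.

## 3. Sketch of the main argument

This section is informal and is not used later.

The ideals in Theorem 1.4 correspond to lattice points $\xi\in\mathbb Z^3$ of size $X\approx M^{1/3}$. On a line $\xi=\alpha+t\nu$, reciprocity turns the summand into the exponential of a rational function of $t$ modulo $dq$, where $q$ is essentially the norm of the cross product $\alpha\times\nu$. We use very short lines, with $t$ at most a tiny power of $X$, so that $\nu$ can be almost as large as $X$. There are then nearly $X^6=M^2$ possible values of $q$.

If $dq$ had only small prime factors, van der Corput differencing would give cancellation along the line. Neither $d$ nor $q$ need be of this form.

The modulus $d$ is imposed on us, and it is far larger than the length of the line. However, the poles of the rational function modulo $d$ depend only on $\alpha/\nu$ modulo $\mathfrak e$. When $N\mathfrak e\le M^{2-\varepsilon}$, many lines with different smooth $q$ share the same poles. Their phases modulo $d$ then have a common source, and Proposition 1.6 removes them. We never estimate an exponential sum modulo $d$.

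The modulus $q$ is ours to choose, but only a small proportion of lines have $q$ smooth. This is where the Bessel inequality enters. We build a weight $W(\gamma)$ that is supported on vectors of nearly smooth norm, and for which $W-1$ has small global norm. By Theorem 1.5(ii), the planes $\Lambda_\gamma$, weighted by $W$, cover the lattice almost evenly. Cutting these planes into lines completes the proof.

## 4. Restricting to a line

Let $\lambda,\mathfrak e,d$ obey (1.1), and let $\mathfrak c$ be one of the fixed class representatives. Identify $\mathfrak c$ with $\mathbb Z^3$ by a fixed basis, and identify $\mathfrak c^\vee:=\mathfrak c^{-1}\mathfrak D^{-1}$ with $\mathbb Z^3$ by the dual basis. Then $\operatorname{Tr}(\xi\gamma)=\xi\cdot\gamma$, and the cross product of two elements of $\mathfrak c$ lies in $\mathfrak c^\vee$. Define the integral cubic forms
$$m(\xi):=N(\xi)/N\mathfrak c\quad(\xi\in\mathfrak c),\qquad q(\gamma):=D\,N\mathfrak c\,N(\gamma)\quad(\gamma\in\mathfrak c^\vee).$$
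Up to sign, these are the norms of the integral ideals $\xi\mathfrak c^{-1}$ and $\gamma\mathfrak c\mathfrak D$.

If $\mathfrak a=\xi\mathfrak c^{-1}$ is cyclic, $(m(\xi),d)=1$ and $\lambda\equiv r\pmod{\mathfrak a}$, put $\Psi(\xi):=e(r/m(\xi))$. For all other $\xi\in\mathfrak c$, put $\Psi(\xi):=0$. In particular $\Psi$ is supported on primitive vectors.

Subscripts $1,2,3$ will denote the three embeddings of $K$ into $\mathbb C$ or into $\overline{\mathbb Q}_p$. If $\gamma=\xi\times\nu$, then writing the triple product in terms of conjugates gives
$$\kappa\gamma_1=\xi_2\nu_3-\xi_3\nu_2\tag{4.1}$$
and its cyclic permutations. Here $\kappa$ is the determinant formed by the conjugates of the basis of $\mathfrak c$, so $\kappa^2=D(N\mathfrak c)^2$. If $p\nmid d$, then $p$ is unramified, $\kappa$ is a $p$-adic unit, and all of $\lambda_i,\xi_i,\nu_i,\gamma_i$ are $p$-integral.

Let $E_p$ be the character of $\mathbb Q_p$ that is trivial on $\mathbb Z_p$ and agrees with $e(\cdot)$ on $\mathbb Z[1/p]$. Thus $e(x)=\prod_pE_p(x)$ for $x\in\mathbb Q$. The next lemma is a coordinate-free form of the reciprocity calculations in [9], [6], [3], which correspond to $\nu=1$.

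**Lemma 4.1 (Reciprocity).** *Let $\xi,\nu\in\mathfrak c$ be linearly independent, and put*
$$\gamma:=\xi\times\nu,\qquad q:=q(\gamma),\qquad F=F(\xi,\nu):=\frac1q\operatorname{Tr}\frac{\lambda\gamma\nu^2}{\xi}.$$
*Then*
$$\Psi(\xi)=e(-F)\prod_{p\mid dq}\phi_p(\xi,\nu),$$
*where the functions $\phi_p$ are bounded by $1$ and have the following properties.*

*(i) If $p\nmid m(\xi)$, then $\phi_p=E_p(F)$.*

*(ii) If $p\mid m(\xi)$ and $p\mid d$, then $\phi_p=0$.*

*(iii) If $p\nmid d$ and $p^v\,\|\,q$ with $v\ge1$, then $\phi_p$ is unchanged when $\xi,\nu$ are altered by elements of $p^{2v}\mathfrak c$.*

*Proof.* Write $m=m(\xi)$ and $x_i=\nu_i/\xi_i$, and let $V=(x_2-x_1)(x_3-x_1)(x_3-x_2)$. By (4.1) we have $\kappa\gamma_1=\xi_2\xi_3(x_3-x_2)$, and cyclically. Hence
$$\kappa\operatorname{Tr}(\gamma\nu^2/\xi)=N(\xi)V,\qquad\kappa^3N(\gamma)=-N(\xi)^2V,$$
and so
$$\frac1q\operatorname{Tr}\frac{\gamma\nu^2}{\xi}=-\frac1m.\tag{4.2}$$

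We define $\phi_p$ for every prime. In the cases (i) and (ii) we use the stated values. Suppose that $p\mid m$ and $p\nmid d$. The $p$-part of $\mathcal O/\xi\mathfrak c^{-1}$ is cyclic precisely when only one of the $\xi_i\in\overline{\mathbb Q}_p$ is a non-unit. If it is not cyclic, set $\phi_p:=0$. Otherwise let $\xi_1$ be the non-unit. The first embedding then lands in $\mathbb Q_p$, and we set $\phi_p:=E_p(F+\lambda_1/m)$. By (4.2),
$$F+\frac{\lambda_1}m=\frac1q\sum_{i=2,3}\frac{(\lambda_i-\lambda_1)\gamma_i\nu_i^2}{\xi_i}.\tag{4.3}$$

If $\Psi(\xi)=0$, then some $\phi_p$ vanishes. Otherwise $r/m\in\mathbb Z_p$ for $p\nmid m$, and $r\equiv\lambda_1\pmod{m\mathbb Z_p}$ for $p\mid m$. Thus
$$\Psi(\xi)e(F)=\prod_pE_p(F+r/m)=\prod_p\phi_p.$$

If $p\nmid dq$, then all $\gamma_i$ are units, so by (4.1) at most one $\xi_i$ is a non-unit. The argument of $E_p$ is then integral, by the definition of $F$ or by (4.3). Hence $\phi_p=1$, and the product formula follows.

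Finally we check (iii). Which $\xi_i$ are units depends only on $\xi$ modulo $p$. When $\phi_p\ne0$, it has the form $E_p(A/q)$, where $A$ is integral and only units occur in its denominators. The alteration changes both $A$ and $q$ by multiples of $p^{2v}$, and so changes $A/q$ by an element of $\mathbb Z_p$. ∎

By a *line* we mean a linearly independent pair $(\alpha,\nu)$ in $\mathfrak c$, thought of as the map $t\mapsto\alpha+t\nu$. The vector $\gamma=\alpha\times\nu$ and the *modulus* $q=q(\gamma)\ne0$ do not change along the line. With $\tau:=-\alpha/\nu$, we have
$$F(\alpha+t\nu,\nu)=\frac1q\sum_{i=1}^3\frac{\lambda_i\gamma_i\nu_i}{t-\tau_i}.\tag{4.4}$$
Since $\lambda$ generates $K$, the number
$$d^*:=d\prod_{i<j}(d\lambda_i-d\lambda_j)^2$$
is a non-zero integer.

**Lemma 4.2 (Kloosterman factor).** *Let $(\alpha,\nu)$ be a line of modulus $q$. Suppose that $p\,\|\,q$ and $p\nmid d^*m(\nu)$. Then there are integers $a,t_0$ with $p\nmid a$ such that*
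$$\phi_p(\alpha+t\nu,\nu)=e\big(a\,\overline{(t-t_0)}/p\big)$$
*for all integers $t$ outside at most three classes modulo $p$.*

*Proof.* We work in $\overline{\mathbb Q}_p$, with congruences taken modulo the maximal ideal. The $\nu_i$ are units, so the $\tau_i$ are integral. We exclude the classes $t\equiv\tau_i$. For the other $t$, Lemma 4.1(i) applies.

As $p$ is unramified and $p\,\|\,q$, exactly one $\gamma_i$ is a non-unit, say $\gamma_1$. Then (4.1) gives $\tau_2\equiv\tau_3$, and $\operatorname{Tr}(\gamma\nu)=0$ gives $\gamma_3\nu_3\equiv-\gamma_2\nu_2$. By (4.4),
$$qF(\alpha+t\nu,\nu)\equiv\frac{(\lambda_2-\lambda_3)\gamma_2\nu_2}{t-\tau_2}.$$
The numerator is a unit because $p\nmid d^*$. The left side is a ratio of polynomials over $\mathbb Z_p$ with monic denominator, so its reduction lies in $\mathbb F_p(t)$. The pole and the residue on the right therefore lie in $\mathbb F_p$. Since $q/p$ is a unit, $E_p(F)$ has the required form. ∎

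## 5. Cancellation on lines of smooth modulus

We begin with a simple version of the $q$-analogue of van der Corput's method (compare [5], [6]).

**Lemma 5.1 (Differencing).** *Let $s\ge1$, and let $g_1,\dots,g_s:\mathbb Z\to\mathbb C$ be bounded by $1$, with periods $q_1,\dots,q_s\le Q$ coprime to $p$. Let $g(t):=e(a\overline{(t-t_0)}/p)$, where $p\nmid a$ and $\bar0:=0$. Then*
$$\mathbb E_{t\in[T]}\,g(t)g_1(t)\cdots g_s(t)\ll_sp^{-2^{-s-1}}+pQ/T.$$

*Proof.* Replace $t$ by $t+q_1h_1+\dots+q_sh_s$ and average over $h_1,\dots,h_s\in[p]$. This costs $O_s(pQ/T)$. For fixed $t$, the factor $g_i$ does not depend on $h_i$, and each $q_ih_i$ is uniformly distributed modulo $p$. After $s$ applications of Cauchy–Schwarz, the $2^s$-th power of the modulus of the $h$-average is therefore at most
$$\mathbb E_{h\in\mathbb F_p^s}\,\mathbb E_{y\in\mathbb F_p}\,e\Big(\frac ap\sum_{\epsilon\in\{0,1\}^s}(-1)^{\epsilon_1+\dots+\epsilon_s}\,\overline{(y+\epsilon\cdot h)}\Big).$$
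For all but a proportion $O_s(1/p)$ of the $h$, the numbers $\epsilon\cdot h$ are distinct. Weil's bound (see [13]) states that the complete exponential sum of a rational function over $\mathbb F_p$ of bounded degree, having a simple pole, is $O(\sqrt p)$. Hence the display is $O_s(p^{-1/2})$. ∎

For the rest of this section, and in Section 7, let $X$ be large and assume that
$$N\mathfrak e\le X^{6-\varepsilon},\qquad d\le X^{12},\qquad|\lambda|_\infty\le X.\tag{5.1}$$
Put
$$Y:=X^{\varepsilon/10^4},\qquad T:=Y^5.$$
Note that a non-zero integer of size $X^{O(1)}$ has only $O(1)$ prime factors above $Y$.

Let $\mathcal P$ be the set of primes in $(Y,2Y]$ that are norms of ideals and do not divide $d^*$. The prime ideal theorem gives $|\mathcal P|\gg Y/\log Y$. Let $k=O(1)$ be the largest integer with $(2Y)^k\le X^6Y^{-87}$, and let $\mathcal N$ be the set of products of $k$ distinct primes from $\mathcal P$. Then
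$$X^6Y^{-88}\ll n\le X^6Y^{-87}\quad(n\in\mathcal N),\qquad|\mathcal N|\gg(Y/\log Y)^k.\tag{5.2}$$
In particular $|\mathcal N|\ge X^6Y^{-89}$.

**Definition 5.2 (Good lines).** Let $n\in\mathcal N$. A line $(\alpha,\nu)$ of modulus $q$ is *$n$-good* if $|\alpha|,|\nu|\le2X$, if $n\mid q$, and if $p\nmid m(\nu)$ for every $p\mid n$ with $p\,\|\,q$.

**Proposition 5.3 (Good lines cancel).** *For all but at most $|\mathcal N|/Y$ of the $n\in\mathcal N$, every $n$-good line satisfies*
$$|\mathbb E_{t\in[T]}\Psi(\alpha+t\nu)|\le X^{-\delta}.\tag{5.3}$$

*Proof.* Suppose not. Then there are at least $X^6Y^{-90}$ exceptional $n$. For each of them choose an $n$-good line violating (5.3), and write its modulus as $q=nq'$. Since $q\ll X^6$, we have $0<|q'|\le Y^{89}$.

*Step 1: finding many similar lines.* Let $q'_d$ be the largest divisor of $q'$ composed of primes dividing $d$, and put $\mathfrak f:=q'_d\mathfrak e$. Let $\mathcal O_d$ be the ring obtained from $\mathcal O$ by inverting all integers coprime to $d$. It is a semilocal Dedekind domain, so $\mathfrak c\mathcal O_d=\varpi\mathcal O_d$ for some $\varpi$. Because $d\in\mathfrak e$, we also have $\mathcal O_d/\mathfrak f\mathcal O_d=\mathcal O/\mathfrak f$.

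Since $\Psi$ does not vanish identically on the line, some $(\alpha+t\nu)/\varpi$ is a unit of $\mathcal O_d$. So $(\alpha/\varpi,\nu/\varpi)$ defines a point of $\mathbb P^1(\mathcal O/\mathfrak f)$, the set of unimodular pairs modulo units. This set has size
$$N\mathfrak f\prod_{\mathfrak p\mid\mathfrak f}(1+1/N\mathfrak p)\le Y|q'|^3N\mathfrak e.$$

Define the *type* of the line to consist of $q'$, this projective point, and the residue of $(\alpha,\nu)\in\mathbb Z^6$ modulo $q'^4$. The number of types is at most
$$2Y^{89}\cdot Y^{1+3\cdot89}X^{6-\varepsilon}\cdot Y^{24\cdot89}\le Y^{2500}X^{6-\varepsilon}.$$
Hence at least $X^{\varepsilon/2}$ exceptional $n$ have lines of one type.

We regard these $n$ as sets of $k$ primes. By the sunflower lemma [2], any family of more than $k!(B-1)^k$ sets of size $k$ contains $B$ sets whose pairwise intersections all coincide. We obtain $\gg X^{\varepsilon/2k}$ values of $n$, each having a prime factor that divides none of the others. Only $O(1)$ of these primes divide $q'$. So, with $J:=\lceil X^{\varepsilon/3k}\rceil$, we find exceptional $n_1,\dots,n_J$ whose lines have the same type, and primes $p_j\mid n_j$ such that
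$$p_j\nmid q',\qquad p_j\nmid n_i\quad(i\ne j).$$

*Step 2: factorising the summand.* Let $(\alpha,\nu)$ be the $j$-th line and write $\xi=\alpha+t\nu$. We examine the factors in Lemma 4.1.

Apart from at most six integers $t$, we have $|t-\tau_i|\ge1$ in each complex embedding. Then (4.4), (5.1) and (5.2) give $F\ll X^4/|q|\ll1/Y$. So $e(-F)=1+O(1/Y)$.

Suppose $p\mid q'$ and $p\nmid d$. If $p^v\,\|\,q$, then $p^{2v}\mid q'^4$, because $n_j$ is squarefree. By Lemma 4.1(iii), the product of the $\phi_p(\xi,\nu)$ over these primes is a function $b(t)$ that does not depend on $j$.

The primes dividing $d$ contribute $1_{(m(\xi),d)=1}\prod_{p\mid d}E_p(F)$. Fix a representative $(\alpha_*,\nu_*)$ of the common projective point. Let $z(t)\in\mathcal O/\mathfrak f$ be the inverse of $\alpha_*+t\nu_*$ when this exists, and $0$ otherwise. There is a unit $u$ of $\mathcal O/\mathfrak f$, depending on $j$, with $u(\alpha/\varpi,\nu/\varpi)\equiv(\alpha_*,\nu_*)$. When $(m(\xi),d)=1$, the element $\varpi/\xi$ lies in $\mathcal O_d$ and is congruent to $uz(t)$ modulo $\mathfrak f$. Moreover $F=\operatorname{Tr}(\beta\varpi/\xi)$, where
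$$\beta:=\frac{\lambda\gamma\nu^2}{q\varpi}\in(\mathfrak f\mathfrak D)^{-1}\mathcal O_d.$$
The inclusion holds because $\lambda\in\mathfrak e^{-1}$, $\gamma\nu^2\in\mathfrak c\mathfrak D^{-1}$ and $q\mathcal O_d=q'_d\mathcal O_d$. It shows that the additive character $y\mapsto\prod_{p\mid d}E_p(\operatorname{Tr}(\beta y))$ of $\mathcal O_d$ is trivial on $\mathfrak f\mathcal O_d$. Hence there is an additive character $\chi_j$ of $\mathcal O/\mathfrak f$ with
$$\prod_{p\mid d}E_p(F)=\chi_j(z(t))\qquad\text{whenever }(m(\xi),d)=1.$$

For $p\mid d$, the polynomial $m(\alpha+t\nu)$ is non-zero modulo $p$, again because $\Psi$ does not vanish on the line. So the $O(1)$ primes $p\mid d$ with $p>Y$ divide it for only $O(T/Y)$ values of $t\in[T]$. Altogether, outside $O(T/Y)$ values of $t\in[T]$,
$$\Psi(\alpha+t\nu)=b(t)\chi_j(z(t))\omega_j(t)+O(1/Y),\tag{5.4}$$
where
$$\omega_j(t):=\prod_{p\mid n_j,\ p\nmid q'}\phi_p(\alpha+t\nu,\nu)\prod_{p\mid d,\ p\le Y}1_{p\nmid m(\alpha+t\nu)}.$$

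*Step 3: removing the characters.* Let $\ell=O(1)$ be the least integer with $J^\ell\ge X^8$. Take distinct $S,S'\subset[J]$ of size $\ell$, and choose $j\in S\setminus S'$.

Exactly one factor of $\omega_S\overline{\omega_{S'}}$ belongs to the prime $p_j$. As the $j$-th line is good, Lemma 4.2 applies to that factor. Each of the $O(1)$ other factors $\phi_p$ has period $p^2\le4Y^2$, by Lemma 4.1(iii). The primes $p\le Y$ dividing $d$ can be gathered into $O(1)$ blocks with product at most $Y^2$, so the indicator functions combine into $O(1)$ functions of period at most $Y^2$. All these periods are coprime to $p_j$. Lemma 5.1 now gives
$$\mathbb E_{t\in[T]}\,\omega_S(t)\overline{\omega_{S'}(t)}\ll X^{-c_1}$$
for some $c_1=c_1(\varepsilon)>0$.

Apply Proposition 1.6 with $Z=\mathcal O/\mathfrak f$, which has order at most $X^7$. Together with (5.4), it shows that the left side of (5.3), averaged over our $J$ lines, is $O(X^{-c_2})$ for some $c_2=c_2(\varepsilon)>0$. For $\delta<c_2$ and $X$ large, this is a contradiction. ∎

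## 6. Proof of the Bessel inequality

We first collect some facts about lattices. For $\gamma\ne0$, the planar lattice $\Lambda_\gamma$ has covolume $V=|\gamma|/\gcd(\gamma)$. It has a basis whose lengths are the successive minima $1\le\sigma_1\le\sigma_2$, and $\sigma_1\sigma_2\asymp V$. The number of its points of length at most $B$ is
$$\pi B^2/V+O(1+B/\sigma_1).\tag{6.1}$$
The number of primitive ones is $O(1+B^2/V)$, since there are at most two when $B<\sigma_2$. In particular, if $\gamma\in\mathcal S(H)$ then $\Lambda_\gamma$ contains $O(L)$ points of $\mathcal S(X)$.

For all $A,B>0$ we have
$$\#\{(\xi,\gamma):0<|\xi|\le A,\ 0<|\gamma|\le B,\ \xi\cdot\gamma=0\}\ll A^2B^2.\tag{6.2}$$
Indeed, we may assume $A\le B$, and then (6.1) bounds the count by $O(B^2\sum_\xi\gcd(\xi)/|\xi|)$.

Call $\gamma\in\mathcal S(H)$ *regular* if $\sigma_1\ge XL^{-3/4}$. In that case $\sigma_2\ll XL^{-1/4}$. By (6.2), only $O(H^3L^{-1/2})$ vectors in $\mathcal S(H)$ are irregular.

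Finally, suppose that a lattice of rank $j\le3$ and covolume $V$ has a fundamental domain of diameter $O(\eta X)$, where $\eta\le1$. Comparing sums with integrals, for any coset $C$ in its span and any $\Phi$ with $\|\Phi\|_{\rm Lip}\le1$ we have
$$\sum_{\xi\in C,\ X/2<|\xi|\le X}\Phi(\xi/X)=\frac{X^j}V\Big(\int_{1/2<|y|\le1}\Phi(y)\,dy+O(\eta)\Big),\tag{6.3}$$
the integral being taken in that span.

*Proof of Theorem 1.5(i).* Put $\eta:=\|u\|_X+1/L$, which we may assume is small, and $R:=\eta^{-1/65}$. Fix a smooth function $w\ge1_{[1/2,1]}$ supported in $[1/4,2]$. It suffices to show that
$$\sum_{\xi,\xi'}u(\xi)\overline{u(\xi')}\sum_{\substack{\gamma\text{ primitive}\\\gamma\cdot\xi=\gamma\cdot\xi'=0}}w(|\gamma|/H)\ll\frac{H^3L^2}R.\tag{6.4}$$
Note that $H^3L^2=X^2H^2L=X^6/L$.

By (6.2), the pairs $\xi'=\pm\xi$ contribute $O(X^2H^2)$, which is acceptable. For the other pairs, $\gamma=\pm(\xi\times\xi')/g$ with $g=\gcd(\xi\times\xi')$. By Möbius inversion the inner sum equals
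$$2\sum_{g\le4L}\sum_{l\ge1}\mu(l)\,1_{gl\mid\xi\times\xi'}\,w\Big(\frac{|\xi\times\xi'|}{gH}\Big).$$
This expression vanishes when $\xi'=\pm\xi$, so we may sum it over all pairs.

The vectors $\xi$ and $\xi\times\xi'$ determine $\xi'$ up to an integer multiple of $\xi$, hence in $O(1)$ ways. Applying (6.2) to $\xi$ and $(\xi\times\xi')/gl$, we see that each pair $g,l$ contributes $O(X^2H^2/l^2)$. So the terms with $g\le L/R$ or $l>R$ are acceptable.

For $g>L/R$, the function $(y,y')\mapsto w(L|y\times y'|/g)$ is smooth, and its derivatives of order $j$ are $O_j(R^j)$ for $|y|,|y'|\le2$. Applying a smooth cutoff and expanding in a Fourier series, we may write it for $|y|,|y'|\le1$ as
$$\sum_{h,h'\in\mathbb Z^3}c_g(h,h')\,e\Big(\frac{h\cdot y-h'\cdot y'}4\Big),\qquad c_g(h,h')\ll\frac{R^{10}}{(1+|h|+|h'|)^{10}}.$$
Put $u_h(\xi):=u(\xi)e(h\cdot\xi/4X)$. Each $n=gl$ lies in $(L/R,4LR]$ and arises at most $R$ times. The remaining terms of (6.4) are therefore
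$$\ll R^{11}\sum_{h,h'}(1+|h|+|h'|)^{-10}\sum_{L/R<n\le4LR}\Big|\sum_{n\mid\xi\times\xi'}u_h(\xi)\overline{u_{h'}(\xi')}\Big|.\tag{6.5}$$

For primitive vectors, $n\mid\xi\times\xi'$ means that $\xi'$ is a unit multiple of $\xi$ modulo $n$. This is an equivalence relation, and each of its classes meets at most $n$ residue classes modulo $n$. By Cauchy–Schwarz and Plancherel, the innermost sum has modulus at most $\mathcal E_n(h)+\mathcal E_n(h')$, where
$$\mathcal E_n(h):=n\sum_{b\bmod n}\Big|\sum_{\xi\equiv b\ (n)}u_h(\xi)\Big|^2=\frac1{n^2}\sum_{a\bmod n}|\hat u_h(a/n)|^2.$$
Here $a,b\in(\mathbb Z/n\mathbb Z)^3$ and $\hat u_h(y):=\sum_\xi u_h(\xi)e(y\cdot\xi)$. Putting the fractions in lowest terms gives
$$\sum_{L/R<n\le4LR}\mathcal E_n(h)\ll\frac RL\sum_{s\le4LR}\frac1s\sum_{\substack{a\bmod s\\\gcd(a,s)=1}}|\hat u_h(a/s)|^2.$$

The points $a/s$ are $1/X$-separated in $(\mathbb R/\mathbb Z)^3$. For any such set of points, the large sieve [10] bounds the sum of $|\hat u_h|^2$ by $O(X^3\sum_\xi|u(\xi)|^2)=O(X^6)$. We use this for $s>R^{13}$. For $s\le R^{13}$ we use the bound $\hat u_h(a/s)\ll s^3(1+|h|)\eta X^3$, which follows from the definition of $\|u\|_X$. Thus
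$$\sum_{L/R<n\le4LR}\mathcal E_n(h)\ll\frac{RX^6}L\big(R^{-13}+(1+|h|)^2R^{117}\eta^2\big)\ll(1+|h|)^2\frac{X^6}{LR^{12}}.$$
Inserting this into (6.5) proves (6.4). ∎

*Proof of Theorem 1.5(ii).* Put
$$u(\xi):=1_{\mathcal S(X)}(\xi)\,\frac X{H^2}\sum_{\gamma\in\Lambda_\xi}G(\gamma).$$
By (6.1), $u=O(1)$. Since $XHL=X^3$, part (i) and Cauchy–Schwarz give
$$\sum_\xi|u(\xi)|^2=\frac X{H^2}\sum_\gamma G(\gamma)\sum_{\xi\in\Lambda_\gamma}\overline{u(\xi)}\ll X^3(\|u\|_X+1/L)^{1/130}.$$
Now let $\eta:=\|G\|_H+1/L$, which we may assume is small, and $R:=\eta^{-1/12}$. It is enough to show that $\|u\|_X\ll1/R$.

Take $s,b,\Phi$ as in the definition of the norm. For $s>R$ the trivial bound suffices, so let $s\le R$. We must show that
$$\frac X{H^2}\sum_\gamma G(\gamma)\sum_{\xi\in\Lambda_\gamma\cap\mathcal S(X),\ \xi\equiv b\ (s)}\Phi(\xi/X)\ll\frac{X^3}R.\tag{6.6}$$
The irregular $\gamma$ contribute $O(X^3L^{-1/2})$. For regular $\gamma$, we detect the primitivity of $\xi$ by $\sum_{l\mid\xi}\mu(l)$. By (6.2), the terms $l>R$ contribute $O(X^3/R)$.

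Let $l\le R$. Since $\gamma$ is primitive, the vectors $\xi\in l\Lambda_\gamma$ with $\xi\equiv b\pmod s$ form exactly
$$r_l(\gamma):=\#\{a\bmod s:\ a\cdot\gamma\equiv0,\ la\equiv b\pmod s\}\le s^2$$
cosets of $ls\Lambda_\gamma$. By (6.3), the sum of $\Phi(\xi/X)$ over those with $X/2<|\xi|\le X$ is
$$\frac{L\,r_l(\gamma)}{l^2s^2}\big(\Phi^*(\gamma/H)+O(R^2L^{-1/4})\big),\qquad\Phi^*(v):=\frac1{|v|}\int_{y\perp v,\ 1/2<|y|\le1}\Phi(y)\,dy.$$
Rotating the plane of integration shows that $\Phi^*$ has Lipschitz norm $O(1)$ on $1/2\le|v|\le1$, and we extend it to $\mathbb R^3$ with the same property. Also $r_l(\gamma)$ depends only on $\gamma$ modulo $s$.

We restore the irregular $\gamma$ to the main term, at a cost of $O(X^3L^{-1/2})$, and split $\gamma$ into its $s^3$ residue classes. The terms $l\le R$ then contribute $O(X^3(R^3\|G\|_H+R^2L^{-1/4}))$ to (6.6). This is $O(X^3/R)$. ∎

## 7. Proof of Theorem 1.4

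We keep the notation of Sections 4 and 5, and first prove a weighted form of the theorem.

**Proposition 7.1 (Weighted estimate).** *Assume (1.1) and (5.1). If $\|\Phi\|_{\rm Lip}\le1$ and $\Phi$ vanishes outside $1/2<|y|\le1$, then*
$$\sum_{\xi\in\mathfrak c}\Psi(\xi)\Phi(\xi/X)\ll X^{3-\delta}.$$

*Proof.* Put $L:=Y^{24}$ and $H:=X^2/L$. By (5.2), $n^{1/3}\le H/Y^5$ for all $n\in\mathcal N$.

*Step 1: a weight on planes.* For each $p\in\mathcal P$ choose an ideal of norm $p$. For $n\in\mathcal N$, let $\mathfrak n$ be the corresponding product of ideals, and put $\Gamma_n:=\mathfrak n\mathfrak c^\vee$. This lattice has index $n$ in $\mathfrak c^\vee=\mathbb Z^3$, and $n\mid q(\gamma)$ for all $\gamma\in\Gamma_n$. Its non-zero vectors therefore have length $\gg n^{1/3}$. By Minkowski's second theorem, it has a fundamental domain of diameter $O(n^{1/3})$. Define
$$W(\gamma):=\mathbb E_{n\in\mathcal N}\,n1_{\Gamma_n}(\gamma),\qquad G:=(W-1)1_{\mathcal S(H)}.$$
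A vector with $0<|\gamma|\le H$ lies in $O(1)$ of the $\Gamma_n$. By (5.2), $W(\gamma)\ll\log^kX$ for such vectors.

We claim that $\|G\|_H\ll1/Y$. Take $s,b,\Phi_0$ as in the definition of this norm. The trivial bound handles $s>Y$. For $s\le Y$, detect primitivity by $\sum_{l\mid\gamma}\mu(l)$. The terms $l>Y$ contribute $O(H^3Y^{-2}\log^kX)$.

For $l\le Y$, the conditions $l\mid\gamma$ and $\gamma\equiv b\pmod s$ define either the empty set or a coset of $[l,s]\mathbb Z^3$. As $n$ is coprime to $ls$, such a coset meets $\Gamma_n$ in a coset of $[l,s]\Gamma_n$. By (6.3), the sums of $n1_{\Gamma_n}(\gamma)\Phi_0(\gamma/H)$ and of $\Phi_0(\gamma/H)$ over this coset, restricted to $H/2<|\gamma|\le H$, have the same main term. They differ by $O(H^3Y^{-5})$. Averaging over $n$ and summing over $l$ proves the claim.

*Step 2: covering the lattice by planes.* Apply Theorem 1.5(ii) to a constant multiple of $G/\log^kX$. By Cauchy–Schwarz,
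$$\sum_{\xi\in\mathcal S(X)}\Big|\frac X{H^2}\sum_{\gamma\in\Lambda_\xi\cap\mathcal S(H)}(W(\gamma)-1)\Big|\ll X^{3-\delta}.$$
For $\xi\in\mathcal S(X)$, Möbius inversion and (6.1) give
$$|\Lambda_\xi\cap\mathcal S(H)|=\frac9{2\pi}\frac{H^2}{|\xi|}+O(H\log H).$$
Together these show that
$$\sum_{\xi\in\mathcal S(X)}\Big|1-\frac{2\pi}9\frac{|\xi|}{H^2}\sum_{\gamma\in\Lambda_\xi\cap\mathcal S(H)}W(\gamma)\Big|\ll X^{3-\delta}.$$
Put $\tilde\Phi(y):=|y|\Phi(y)$ and $B(\gamma):=\sum_{\xi\in\Lambda_\gamma}\Psi(\xi)\tilde\Phi(\xi/X)$. Since $\Psi$ is supported on primitive vectors, we have $B(\gamma)\ll L$ for $\gamma\in\mathcal S(H)$, and
$$\sum_\xi\Psi(\xi)\Phi(\xi/X)\ll\frac X{H^2}\,\mathbb E_{n\in\mathcal N}\,n\sum_{\gamma\in\Gamma_n\cap\mathcal S(H)}|B(\gamma)|+X^{3-\delta}.\tag{7.1}$$

Each $\Gamma_n$ has $O(H^3/n)$ points in $\mathcal S(H)$. So the exceptional $n$ of Proposition 5.3 contribute $O(X^3/Y)$ to (7.1). The irregular $\gamma$ contribute $O(X^3L^{-1/2}\log^kX)$. It now suffices to prove
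$$B(\gamma)\ll LX^{-\delta}\tag{7.2}$$
when $n$ is not exceptional and $\gamma\in\Gamma_n\cap\mathcal S(H)$ is regular.

*Step 3: cutting a plane into good lines.* The lattice $\Lambda_\gamma$ has a basis $\nu',\nu''$ with $\nu'\times\nu''=\gamma$ and with lengths $O(XL^{-1/4})=O(X/Y^6)$.

Let $p\mid n$ with $p\,\|\,q(\gamma)$. The polynomial $m(\nu'+t\nu'')$ is non-zero modulo $p$. Otherwise $\nu'_i$ and $\nu''_i$ would both be non-units in some embedding. By (4.1) two conjugates of $\gamma$ would then be non-units, and $p^2$ would divide $q(\gamma)$. So each of these at most $k$ primes rules out at most three values $t\in\{0,\dots,3k\}$. We choose a surviving value and put $\nu:=\nu'+t\nu''$.

Let $\alpha\in\Lambda_\gamma$ with $|\alpha|\le2X$. If $\alpha$ is not parallel to $\nu$, then $\alpha\times\nu=v\gamma$ for a non-zero integer $v$. The line $(\alpha,\nu)$ has modulus $v^3q(\gamma)$, so it is $n$-good and obeys (5.3). If $\alpha$ is parallel to $\nu$, then $\alpha+t\nu$ is primitive for at most two integers $t$, and the average in (5.3) is $O(1/T)$.

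By regularity there are $O(L)$ such $\alpha$, and $T|\nu|\ll X/Y$. Shifting $\xi$ by $t\nu$ and averaging over $t\in[T]$, we obtain
$$B(\gamma)=\sum_{\alpha\in\Lambda_\gamma}\tilde\Phi(\alpha/X)\,\mathbb E_{t\in[T]}\Psi(\alpha+t\nu)+O(L/Y)\ll LX^{-\delta}.$$
This is (7.2). ∎

We can now prove Theorem 1.4. We may take $M$ large, and treat each ideal class separately. There is a fixed bounded set $\Omega\subset\mathbb R^3$ on which $m>0$, with boundary covered by finitely many Lipschitz images of $[0,1]^2$, such that $\xi\mapsto\xi\mathfrak c^{-1}$ is a bijection from $\mathbb Z^3\cap M^{1/3}\Omega$ to the ideals of norm at most $M$ in the class of $\mathfrak c^{-1}$. This is the usual fundamental domain for the units [12, Chapter VI, §3], with the sign of $\xi$ fixed using $N(-1)=-1$. Thus we must bound $\sum_{\xi\in M^{1/3}\Omega}\Psi(\xi)$.

Let $\eta:=M^{-\delta'}$, where $0<\delta'\le\varepsilon/20$. Replace $1_\Omega$ by a function with values in $[0,1]$ and Lipschitz norm $O(1/\eta)$, which vanishes on $|y|\le\eta$ and agrees with $1_\Omega$ at distance more than $2\eta$ from $\partial\Omega\cup\{0\}$. This costs $O(\eta M)$.

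A radial partition of unity splits the new sum into $O(\log M)$ sums of the kind in Proposition 7.1, with weights of Lipschitz norm $O(1/\eta)$ and with
$$M^{(1-\varepsilon/4)/3}\le X\ll M^{1/3}.$$
In this range, hypotheses (i) and (ii) of Theorem 1.4 imply (5.1). The sum is therefore
$$\ll\eta M+\eta^{-1}M^{1-\delta/3}\log M.$$
Taking $\delta'$ small in terms of $\varepsilon$ proves Theorem 1.4, and with it Theorems 1.3 and 1.1. ∎

**Remark 7.2 (Higher degree).** The argument uses the degree twice. In degree three the modulus of a line is the norm of a freely varying vector, so it can be made smooth. Also, the norm $n^2$ in (2.1) becomes $n^{g-1}$ in degree $g$, and hypothesis (i) of Theorem 1.4 would then fall short of what the sieve needs. We make no claim for degree four or more, where the conjecture remains open; see [14] for one of its recent consequences.

## References

[1] W. Duke, J. B. Friedlander, H. Iwaniec, *Equidistribution of roots of a quadratic congruence to prime moduli*, Ann. of Math. 141 (1995), 423–441.

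[2] P. Erdős, R. Rado, *Intersection theorems for systems of sets*, J. London Math. Soc. 35 (1960), 85–90.

[3] I. Ermoshin, *The largest prime factor of an irreducible cubic polynomial*, arXiv:2602.03642.

[4] T. Foo, *The Bouniakowsky conjecture and the density of polynomial roots to prime moduli*, arXiv:0906.1240.

[5] S. W. Graham, C. J. Ringrose, *Lower bounds for least quadratic non-residues*, in Analytic Number Theory (Allerton Park, 1989), Birkhäuser, 1990, 269–309.

[6] D. R. Heath-Brown, *The largest prime factor of $X^3+2$*, Proc. London Math. Soc. 82 (2001), 554–596.

[7] D. R. Heath-Brown, *Primes represented by $x^3+2y^3$*, Acta Math. 186 (2001), 1–84.

[8] C. Hooley, *On the distribution of the roots of polynomial congruences*, Mathematika 11 (1964), 39–49.

[9] C. Hooley, *On the greatest prime factor of a cubic polynomial*, J. Reine Angew. Math. 303/304 (1978), 21–50.

[10] M. N. Huxley, *The large sieve inequality for algebraic number fields*, Mathematika 15 (1968), 178–187.

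[11] E. Kowalski, K. Soundararajan, *Equidistribution from the Chinese Remainder Theorem*, Adv. Math. 385 (2021); arXiv:2003.12965.

[12] S. Lang, *Algebraic Number Theory*, 2nd ed., Springer, 1994.

[13] C. J. Moreno, O. Moreno, *Exponential sums and Goppa codes I*, Proc. Amer. Math. Soc. 111 (1991), 523–531.

[14] T. Matsusaka, S. Seki, *Some results on naive transcendence in the ring of integers modulo infinitely large primes*, arXiv:2604.25566.

[15] T. Tao, T. Ziegler, *Concatenation theorems for anti-Gowers-uniform functions and Host–Kra characteristic factors*, Discrete Analysis 2016:13.

[16] Á. Tóth, *Roots of quadratic congruences*, Int. Math. Res. Not. 2000, 719–739.

[17] M. Welsh, *Parameterizing roots of polynomial congruences*, arXiv:2008.00538.
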